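# The degree of the Alexander polynomial of a plane curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Alexander polynomial of a plane curve of degree $d$ is a global invariant that depends on both the type and the position of the singularities. The classical bounds for its degree are quadratic in $d$. We prove that for an irreducible curve with arbitrary singularities, a root of order $m$ has multiplicity less than $8d/m$. The degree is therefore at most $d^{1+o(1)}$, and the exponent $1$ is optimal. For reducible curves, we show that either a bound of the same form holds, or the curve is a union of members of a pencil and its Alexander polynomial comes from a weighted homogeneous polynomial in two variables.

## 1. Introduction

Let $C=V(f)\subset\mathbb P^2$ be a reduced complex curve of degree $d\ge2$ with $r$ irreducible components. The group $\mu_d$ acts by scalars on the Milnor fiber $F=\{f=1\}\subset\mathbb C^3$. The **Alexander polynomial** $\Delta_C$ is the characteristic polynomial of $e^{2\pi i/d}$ acting on $H^1(F,\mathbb C)$. By [Ran83], this agrees with the definition in [Lib82] in terms of the fundamental group. Writing $\Phi_m$ for the $m$-th cyclotomic polynomial, we have
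$$\Delta_C(t)=(t-1)^{r-1}\prod_{m\mid d,\ m>1}\Phi_m(t)^{h_m}.$$

We are interested in how fast $\deg\Delta_C$ can grow with $d$. The numbers $h_m$ compute the irregularity of the cyclic planes branched along $C$, whose study goes back to Zariski [Zar31]. Libgober's divisibility theorems [Lib82] give $h_m\le d-2$, and hence $\deg\Delta_C\le(d-1)(d-2)$ for irreducible $C$. If $C$ is irreducible with only nodes and ordinary cusps, then only $m=6$ contributes. In that case Cogolludo-Agustín and Libgober proved that $\deg\Delta_C\le\frac53d-2$ [CL14], and Kloosterman improved the constant [Klo13].

For arbitrary singularities, roots of large order do occur. The irreducible curves of Zariski and Oka [Oka75] have $d=pq$ and $\deg\Delta_C=(p-1)(q-1)$. Thus the growth exponent lies between $1$ and $2$. To our knowledge, no subquadratic bound was known without a restriction on the singularities. We show that a root of large order must have small multiplicity.

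**Theorem 1.1.** *Let $C$ be a reduced plane curve of degree $d$ with $r$ irreducible components, and let $m>1$ divide $d$. Then*
$$h_m\le r-2+\frac{8d}{m}.$$
*If $m$ is odd, then $h_m\le r-2+2d/m$.*

This determines the exponent. We write $\tau(d)$ for the number of divisors of $d$, and recall that $\tau(d)=d^{o(1)}$.

**Corollary 1.2.** *Every irreducible plane curve of degree $d$ satisfies $\deg\Delta_C<8\,d\,\tau(d)$. If $A(d)$ is the maximum of $\deg\Delta_C$ over these curves, then*
$$\limsup_{d\to\infty}\frac{\log A(d)}{\log d}=1.$$

**Remark 1.3.** For odd $m=d$, Theorem 1.1 reads $h_d\le r$, and equality occurs (Example 3.5). We do not know whether the factor $\tau(d)$ in Corollary 1.2 can be replaced by a constant.

A reducible curve can have an Alexander polynomial of quadratic degree. Let $P,Q$ be coprime forms of degrees $p,q$. Let $G(u,v)$ be reduced and weighted homogeneous of degree $d$ for the weights $(p,q)$, and let $\Delta_G$ be the characteristic polynomial of the monodromy on $H^1(\{G=1\},\mathbb C)$. It has degree $(d/p-1)(d/q-1)$ by [MO70]. If $f=G(P,Q)$, then $F$ dominates $\{G=1\}$, so $\Delta_G$ divides $\Delta_C$. Our second result says that every large Alexander polynomial arises in this way.

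**Theorem 1.4.** *Let $C=V(f)$ be a reduced plane curve of degree $d$ with $\deg\Delta_C\ge20\,d\,\tau(d)$. Then $f=G(P,Q)$ for some $P,Q,G$ as above, and $\Delta_C/\Delta_G$ is a power of $t-1$.*

In particular, most integers up to $(d-1)^2$ do not occur as degrees when $d$ is large.

**Corollary 1.5.** *For every reduced plane curve of degree $d$, either $\deg\Delta_C<20\,d\,\tau(d)$, or $|\deg\Delta_C-d^2/k|<2d$ for some positive integer $k$.*

The proofs concern the integrals of holomorphic $1$-forms on the cyclic cover $w^d=f$. Along $C$, the integrals in a given eigenspace all have the form $f^cg$, with $g$ holomorphic and with the same exponent $c$. As a result, their Wronskian has a much smaller pole than one would expect. By Galois conjugation, we can take $c$ within $2/m$ of $1/2$.

The tools are classical. Wronskians in several variables appear in [Rot55], and those indexed by sets of monomials closed under division are studied in [Ete23]. The use of wedge products on cyclic planes goes back to de Franchis (see [CC93]). For the relation between cohomology of local systems and pencils, see [Ara97], [ACM13].

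### Outline

In §2 we collect the facts we need about the cyclic cover and its pencils. We establish the Wronskian inequality in §3.1, and deduce Theorem 1.1 and Corollary 1.2 in §3.2 and §3.3. Theorem 1.4 and Corollary 1.5 are proved in §4.

## 2. Preliminaries

We describe $h_m$ in terms of holomorphic forms in §2.1, and the contribution of a pencil in §2.2. Choose coordinates so that $z=0$ is not a component of $C$. Unless stated otherwise, we work in the affine chart $z=1$.

### 2.1. The cyclic cover

Let $S$ be the minimal resolution of the normal surface $\{w^d=f(x,y,z)\}\subset\mathbb P^3$. An element $\zeta\in\mu_d$ acts on $S$ by $w\mapsto\zeta w$. The map $S\to\mathbb P^2$ is étale outside $C$, and $F$ is the open subset $w\neq0$. For $0<a<d$, set
$$W_a:=\{\omega\in H^0(S,\Omega^1_S):\zeta^*\omega=\zeta^a\omega\ \text{ for all }\zeta\in\mu_d\}.$$
The following lemma is well known (see [Lib82]).

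**Lemma 2.1.** *If $a$ has order $m>1$ in $\mathbb Z/d$, then $h_m=\dim W_a+\dim W_{d-a}$. Moreover, $h_m\le d-2$.*

*Proof.* The cokernel of $H^1(S)\hookrightarrow H^1(F)$ is the space of relations among the classes of the components of $S\setminus F$. The exceptional curves have independent classes. A relation is therefore determined by its coefficients on the components of $C$, which are fixed by $\mu_d$. Hence $H^1(S)$ and $H^1(F)$ have the same nontrivial eigenspaces, and the first claim follows from the Hodge decomposition.

By the Lefschetz theorem, $H^1(F)$ injects into $H^1$ of the Milnor fiber of a reduced binary form of degree $d$. There the characteristic polynomial is $(t-1)(t^d-1)^{d-2}$. ∎

We will choose $a$ as close to $d/2$ as possible. For $m>2$ dividing $d$, put
$$a_m:=\frac dm\cdot\frac{m-\epsilon_m}{2},\qquad \epsilon_m:=\begin{cases}1& m\text{ odd},\\ 2& m\equiv0\bmod4,\\ 4& m\equiv2\bmod4,\end{cases}$$
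and put $a_2:=d/2$ if $d$ is even. Then $a_m$ has order $m$ and $d/6\le a_m\le d/2$. Further, $a_m\ge d/4$ unless $m=6$.

Near a smooth point of $C$, take local coordinates $(f,v)$ on the plane, so that $(w,v)$ are local coordinates on $S$. A form $\omega\in W_a$ is closed, and its primitive vanishing at the origin transforms like $w^a$. Thus
$$\omega=d(w^ag)=d(f^{a/d}g),\qquad g\text{ a local holomorphic function on the plane.}\tag{2.1}$$

**Lemma 2.2.** *If $\omega\in W_a$, $\omega'\in W_b$ and $a+b\ge d$, then $\omega\wedge\omega'=0$.*

*Proof.* The rational function $w^{d-a-b}\,\omega\wedge\omega'/(dx\wedge dy)$ is $\mu_d$-invariant. By (2.1), it is regular on $\mathbb A^2\setminus\operatorname{Sing}(C)$, so it is a polynomial. Over the line at infinity, $w$ has a simple pole and $dx\wedge dy$ has a triple pole. The polynomial therefore has degree at most $d-a-b-3<0$. ∎

### 2.2. Equivariant pencils

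**Definition 2.3.** An **equivariant pencil** is a surjective morphism $\pi:S\to B$ with connected fibers, onto a smooth curve of positive genus, such that the action of $\mu_d$ descends to $B$.

We recall the Castelnuovo–de Franchis theorem (see [MP09, §2.1]). If two linearly independent holomorphic $1$-forms $\omega,\omega'$ satisfy $\omega\wedge\omega'=0$, then both are pulled back by a morphism $\pi:S\to B$ onto a curve, with connected fibers. Once a nonzero form $\omega$ is pulled back by such a morphism, so is every holomorphic $1$-form whose wedge product with $\omega$ vanishes. If moreover $\omega\in W_a$, then $\pi$ is equivariant, because its general fibers are the leaves of $\ker\omega$.

Fix an equivariant pencil, and let $M$ be the order of the image of $\mu_d$ in $\operatorname{Aut}(B)$. The curve $B/\mu_d$ is dominated by the plane, so $B/\mu_d=\mathbb P^1$ and $M>1$. We obtain a pencil of plane curves $\phi:\mathbb P^2\dashrightarrow\mathbb P^1$ without fixed components, of some degree $D$. Its general member is irreducible, being the image of a fiber of $\pi$. A member is called **multiple** if its equation is a proper power.

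Write $\mathbb C(B)=\mathbb C(t,\theta)$, where $\theta^M=\rho(t)$ and $\theta$ transforms like $w^{d/M}$. Then $\theta/w^{d/M}\in\mathbb C(x,y)$, so$$\operatorname{div}\rho(\phi)\equiv C\pmod M.$$
In particular, every component of $C$ lies in a member of $\phi$. For $\lambda\in\mathbb P^1$, put $k_\lambda:=\operatorname{ord}_\lambda\rho$. A component $Z$ of multiplicity $\nu$ in the member over $\lambda$ satisfies
$$k_\lambda\nu\equiv\begin{cases}1 \pmod M& \text{if }Z\subset C,\\ 0 \pmod M&\text{otherwise.}\end{cases}\tag{2.2}$$
Let $n$ be the number of branch points of $B\to\mathbb P^1$, that is, the number of $\lambda$ with $M\nmid k_\lambda$.

For $0<j<M$, let $\gamma_\lambda$ be the fractional part of $jk_\lambda/M$. By the Chevalley–Weil formula, the holomorphic forms on $B$ that transform like $\theta^j$ form a space of dimension
$$-1+\sum_{\gamma_\lambda\ne0}(1-\gamma_\lambda).\tag{2.3}$$
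Adding the formulas for $j$ and $M-j$ shows that each eigenspace of $H^1(B,\mathbb C)$ has dimension at most $n-2$. Hence
$$2g(B)\le(M-1)(n-2).\tag{2.4}$$

**Lemma 2.4.** *The pencil $\phi$ has at most two multiple members, and $n\le r+2$.*

*Proof.* The first statement is classical. Suppose that three members are powers, with exponents $e_1,e_2,e_3\ge2$. The corresponding triangle group has a nontrivial finite quotient. This gives a connected cover $B'\to\mathbb P^1$ of degree greater than one, branched only at the three points, with ramification indices dividing the $e_i$. Its normalized pullback to $\mathbb P^2$ is unramified in codimension one, and hence trivial. So $\phi$ lifts to $B'$, contradicting the irreducibility of its general member.

At most $r$ members contain a component of $C$. By (2.2), any other member over a branch point has all its multiplicities divisible by $M/\gcd(k_\lambda,M)\ge2$, and so it is multiple. ∎

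Let $b_m$ be the largest multiplicity of $\Phi_m$ in the characteristic polynomial on $H^1(B)$, taken over all equivariant pencils. If there is no such pencil, we set $b_m=0$. By Lemma 2.4,
$$b_m\le r.\tag{2.5}$$

## 3. The multiplicity of a root

We bound $\dim W_a$ by filtering the integrals of the forms by their order of vanishing at a general point. In §3.1 we prove an inequality for the ranks of this filtration. In §3.2 we show that once the ranks drop to one, what remains is controlled by a pencil. The two are combined in §3.3.

Fix $a$, and let $U\subset S$ be a small ball mapping isomorphically onto an open subset of $\mathbb A^2\setminus C$. Let $V$ be the space of holomorphic functions $\alpha$ on $U$ with $d\alpha\in W_a$. It contains the constants, and $\dim V=\dim W_a+1$. Let $\boldsymbol\alpha$ be the row vector formed by a basis of $V$.

Order the multi-indices $I\in\mathbb N^2$ by degree and then lexicographically. Call $I$ **dependent** if $\partial^I\boldsymbol\alpha$ is a linear combination, with meromorphic coefficients, of the $\partial^{I'}\boldsymbol\alpha$ with $I'<I$. Differentiating such a relation shows that $I+I''$ is then dependent for every $I''$. Thus the independent monomials $\partial^I$ form a set closed under division. Let $H(j)$ be the number of them of degree $j$, so that
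$$H(0)=1,\qquad\sum_{j\ge1}H(j)=\dim W_a.$$

For $o\in U$, let $V_j(o)\subset V$ consist of the functions vanishing to order at least $j$ at $o$. Shrink $U$ so that the independent rows remain linearly independent at every point. Then the $V_j(o)$ form holomorphic subbundles $V_j\subset V\times U$, and $V_j/V_{j+1}$ has rank $H(j)$. By closure under division, $H(j)=0$ implies $V_j=0$.

### 3.1. The Wronskian inequality

**Proposition 3.1.** *Let $J\ge1$ and $N=\sum_{j=1}^JH(j)$. Then*
$$\sum_{j=1}^Jj\,H(j)\le Jd-Na.$$

*Proof.* Let $\mathcal I$ be the set of the $N+1$ independent multi-indices of degree at most $J$. The rows $\partial^I\boldsymbol\alpha$ with $I\in\mathcal I$ are linearly independent. We can therefore complete $\alpha_0=1$ to $\alpha_0,\dots,\alpha_N\in V$ such that
$$\mathcal W:=\det(\partial^I\alpha_i)_{I\in\mathcal I,\ 0\le i\le N}\not\equiv0.$$
Expanding along the column of $\alpha_0$, we see that $\mathcal W$ involves only derivatives of positive order. Hence it extends to a rational function on $S$ that depends only on the forms $d\alpha_i$. This function is regular over $\mathbb A^2\setminus C$ and transforms like $w^{Na}$. It follows that
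$$R:=f^J\,w^{-Na}\,\mathcal W$$
is a nonzero element of $\mathbb C(x,y)$, regular on $\mathbb A^2\setminus C$.

We claim that $R$ is a polynomial. Put $c=a/d$. Near a smooth point of $C$, we may compute $\mathcal W$ using the primitives $f^cg_1,\dots,f^cg_N$ of (2.1). We also write $1=f^cg_0$ with $g_0=f^{-c}$. Since $\mathcal I$ is closed under division, the Leibniz rule expresses the vector $(\partial^I(f^cg))_{I\in\mathcal I}$ in terms of $(\partial^Ig)_{I\in\mathcal I}$ by a triangular matrix with diagonal entries $f^c$. Thus
$$\mathcal W=f^{c(N+1)}\det(\partial^Ig_i)_{I\in\mathcal I,\ 0\le i\le N}.$$
The columns with $i\ge1$ are holomorphic, and the column with $i=0$ is $f^{-c-J}$ times a holomorphic vector. So $\mathcal W$ is $f^{cN-J}$ times a holomorphic function. Therefore $R$ is regular outside a finite subset of $\mathbb A^2$, which proves the claim.

It remains to bound $\deg R$. Near a general point over the line at infinity, the primitives are holomorphic functions of $s=1/x$ and $v=y/x$. In these coordinates,
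$$\partial_x=-s^2\partial_s-sv\,\partial_v,\qquad \partial_y=s\,\partial_v.$$
Both operators send $s^k\mathcal O$ into $s^{k+1}\mathcal O$. Hence $\mathcal W$ vanishes along $s=0$ to order at least $\sum_{I\in\mathcal I}|I|$, and
$$0\le\deg R\le Jd-Na-\sum_{j=1}^Jj\,H(j).\qquad ∎$$

### 3.2. The steps of rank one

The local part of the next proof is a classical argument about higher fundamental forms (compare [GH79]).

**Lemma 3.2.** *Let $a$ have order $m$, and suppose that $H(k)\le1$ for some $k\ge1$. Then $\operatorname{rank}V_k\le\max(1,b_m)$.*

*Proof.* We may assume that $\operatorname{rank}V_k\ge2$. Then $H(k)=1$ and $H(k+1)\ge1$.

Let $o\mapsto\alpha_o$ be a local section of $V_j$, and let $T_o$ be the term of degree $j$ in the Taylor series of $\alpha_o$ at $o$. Differentiate the identities $(\partial^I\alpha_o)(o)=0$, for $|I|<j$, with respect to $o$ in a direction $\xi$. This shows:

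$(*)$ the derivative of the section in the direction $\xi$ lies in $V_{j-1}(o)$, and its term of degree $j-1$ is $-\partial_\xi T_o$.

Take $j=k+1$. Since $H(k)=1$, the two partial derivatives of $T_o$ are linearly dependent. A nonzero $T_o$ is therefore a power $\ell_o^{k+1}$ of a linear form, and $\ell_o^k$ spans the terms of degree $k$ of $V_k(o)$. In particular, the line $\ker\ell_o$ does not depend on the chosen section, and it varies holomorphically with $o$.

Let $\Lambda_o$ be the integral curve of this line field through $o$. By $(*)$, both $V_k$ and $V_{k+1}$ are stable under differentiation along the line field. They are thus constant subspaces of $V$ along $\Lambda_o$.

If $0\ne\alpha\in V_{k+1}(o)$, then the nonzero form $d\alpha\in W_a$ vanishes at every point of $\Lambda_o$, because $k+1\ge2$. Hence $\Lambda_o$ lies on an irreducible algebraic curve $\Gamma_o\subset S$. Every function in $V_k(o)$ vanishes on $\Lambda_o$, so the forms in $dV_k(o)$ restrict to zero on $\Gamma_o$. These forms are therefore pulled back from $\operatorname{Alb}(S)/A_o$, where $A_o$ is the abelian subvariety generated by differences of points of $\Gamma_o$.

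The curves $\Gamma_o$ cover $U$, so there are uncountably many of them. Since $\operatorname{Alb}(S)$ has only countably many abelian subvarieties, infinitely many of these curves give the same subvariety $A$. The map $S\to\operatorname{Alb}(S)/A$ is nonconstant and contracts infinitely many curves, so its image is a curve.

Let $\pi:S\to B$ be its Stein factorization. For $o$ with $A_o=A$, we have
$$dV_k(o)\subset W_a\cap\pi^*H^0(B,\Omega^1_B).$$
So $\pi$ is an equivariant pencil. As $V_k(o)$ contains no nonzero constant, we conclude that $\operatorname{rank}V_k\le b_m$. ∎

### 3.3. The bound for $h_m$

We now prove a more precise form of Theorem 1.1, which will be needed in §4.

**Theorem 3.3.** *Let $m$ divide $d$, with $m\notin\{1,2,6\}$. Then*
$$h_m\le\frac{2\epsilon_md}{m}-2+\max(1,b_m).$$

*Proof.* Put $a=a_m$ and $\kappa=d-2a=\epsilon_md/m$. Since $d/4\le a<d/2$, we have $1\le\kappa\le2a$. We may assume that $h_m\ge2$.

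Suppose first that there is a nonzero $\omega\in W_{d-a}$. By Lemma 2.2, its wedge product with every form in $W_a\oplus W_{d-a}$ is zero. By Castelnuovo–de Franchis, this whole space is pulled back by one equivariant pencil. Thus $h_m\le b_m$.

Now suppose that $W_{d-a}=0$, so that $h_m=\dim W_a$. Let $J\ge0$ be maximal such that $H(j)\ge2$ for all $1\le j\le J$. Write
$$N=\sum_{j=1}^JH(j)=2J+E,\qquad E\ge0.$$
By Lemma 3.2,
$$h_m=N+\operatorname{rank}V_{J+1}\le N+\max(1,b_m).$$
It suffices to show that $N\le2\kappa-2$. This is clear if $J=0$. If $J\ge1$, then Proposition 3.1 gives $J(J+1)\le Jd-(2J+E)a$, that is,
$$aE\le J(\kappa-1-J).$$
It follows that $J\le\kappa-1<2a$, and then that $E\le2(\kappa-1-J)$. Thus $N\le2\kappa-2$. ∎

**Corollary 3.4** (Theorem 1.1)**.** *For every divisor $m>1$ of $d$ we have $h_m\le r-2+8d/m$. For odd $m$ we have $h_m\le r-2+2d/m$.*

*Proof.* For $m\in\{2,6\}$ this follows from $h_m\le d-2$. Otherwise, combine Theorem 3.3 with (2.5). ∎

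The following curves show that the bound can be attained.

**Example 3.5.** Let $p,q>1$ be coprime, and let $P,Q$ be general forms of degrees $p,q$. For general $\lambda_1,\dots,\lambda_r$, put $G=\prod_{i=1}^r(u^q-\lambda_iv^p)$. The curve $C=V(G(P,Q))$ has degree $d=rpq$ and $r$ components. By [MO70],
$$\Delta_G=\frac{(t-1)(t^d-1)^r}{(t^{rp}-1)(t^{rq}-1)}.$$
Since $\Delta_G$ divides $\Delta_C$, we have $h_d\ge r$. For odd $d$, this is equality in Theorem 1.1. For $r=1$, these are the irreducible curves of [Oka75], and $\deg\Delta_G=(p-1)(q-1)$.

*Proof of Corollary 1.2.* For $r=1$, Theorem 1.1 gives $h_m\deg\Phi_m<8d$ for each $m$. Summing over $m$ gives the upper bound. For the lower bound, take $r=1$ and $q=p+1$ in Example 3.5. This gives $A(d)\ge(1-o(1))d$ for $d=p(p+1)$. ∎

## 4. Curves with a large Alexander polynomial

We turn to Theorem 1.4. We first find an equivariant pencil of large genus. We then show that $C$ is a union of members of the corresponding pencil of plane curves, and finally that this pencil accounts for every $h_m$. Throughout this section we assume that
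$$\deg\Delta_C\ge20\,d\,\tau(d).$$

**Lemma 4.1.** *There is an equivariant pencil with $2g(B)>12d$.*

*Proof.* Suppose not. Then $b_m\deg\Phi_m\le12d$ for all $m$. By Theorem 3.3, and by Lemma 2.1 for $m\in\{2,6\}$, we get $h_m\deg\Phi_m\le8d+12d$. Thus
$$\deg\Delta_C\le r-1+20d(\tau(d)-1)<20\,d\,\tau(d),$$
a contradiction. ∎

We fix such a pencil $\pi:S\to B$ and use the notation of §2.2. Since $M\le d$ and $n-2\le r\le d$, inequality (2.4) gives
$$n\ge15,\qquad M\ge14.\tag{4.1}$$

**Lemma 4.2.** *We have $M>D$.*

*Proof.* For a branch point $\lambda$, let $d_\lambda$ be the total degree of the components of $C$ contained in the member over $\lambda$. Then $\sum d_\lambda=d$. By (2.2), all other components of this member have multiplicity at least two. Its support therefore has degree at most $d_\lambda+(D-d_\lambda)/2$.

Apply the Riemann–Hurwitz formula to the restriction of $\phi$ to a general line. We obtain
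$$\sum_\lambda\frac{D-d_\lambda}{2}\le2D-2,$$
and so $(n-4)D<d$. If $M\le D$, then (2.4) gives $2g(B)\le M(n-4)+2M<3d$, contrary to the choice of $\pi$. ∎

**Lemma 4.3.** *We can write $f=G(P,Q)$ as in Theorem 1.4, in such a way that $B$ is equivariantly isomorphic to the smooth compactification of $\{G=1\}$.*

*Proof.* Consider a member of $\phi$ that contains a component of $C$. By (2.2), $k_\lambda$ is a unit modulo $M$. Every multiplicity $\nu$ in this member satisfies $0<\nu\le D<M$, so $k_\lambda\nu\not\equiv0\pmod M$. By (2.2) again, all components of the member lie in $C$, and they all have the same multiplicity.

By Lemma 2.4, we can choose the coordinate $t$ so that all multiple members lie over $\{0,\infty\}$. Write $\phi=P^e/Q^{e'}$, where $P,Q$ are coprime forms and neither is a proper power. Let $\lambda_1,\dots,\lambda_{n'}$ be the branch points in $\mathbb C^*$. The members over these points are not multiple. Hence they are reduced and contained in $C$, and $k_{\lambda_i}\equiv1\pmod M$. It follows that $f=G(P,Q)$, where, up to a constant factor,
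$$G=u^\delta v^{\delta'}\prod_{i=1}^{n'}(u^e-\lambda_iv^{e'}),\qquad\delta,\delta'\in\{0,1\}.$$

Multiplying $\theta$ by an element of $\mathbb C(t)$, we may assume that $\rho=t^{k_0}\prod_i(t-\lambda_i)$. In homogeneous coordinates, $\rho(\phi)$ is then a constant times $f$ times a Laurent monomial in $P,Q$. The divisor of this monomial is divisible by $M$. Since $P$ and $Q$ are not proper powers, both of its exponents are divisible by $M$.

So on $F=\{f=1\}$, the function $\theta$ is a constant times a Laurent monomial in $P,Q$. Thus $\mathbb C(B)\subset\mathbb C(P,Q)$ inside $\mathbb C(F)$. The larger field is the function field of the irreducible curve $\{G=1\}$. As $\pi$ has connected fibers, $\mathbb C(B)$ is algebraically closed in $\mathbb C(F)$. The two fields are therefore equal. ∎

**Lemma 4.4.** *For every $m>1$ dividing $d$, the polynomial $\Phi_m$ has multiplicity $h_m$ in the characteristic polynomial on $H^1(B)$.*

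*Proof.* Take $j=M-\lfloor M/6\rfloor$. By (4.1), we have $n'\ge13$ and $1-j/M\ge1/9$. Since $\gamma_{\lambda_i}=j/M$ for each $i$, the dimension (2.3) is at least $13/9-1>0$. So $\pi$ pulls back a nonzero form $\omega\in W_b$ with $b=jd/M\ge5d/6$.

Both $a_m$ and $d-a_m$ are at least $d/6$. By Lemma 2.2, every form in $W_{a_m}$ or $W_{d-a_m}$ has zero wedge product with $\omega$, and hence is pulled back from $B$. We conclude by Lemma 2.1. ∎

*Proof of Theorem 1.4 and Corollary 1.5.* Let $r_G$ be the number of irreducible factors of $G$, so that $1\le r_G\le r$. The curve $\{G=1\}$ has one point at infinity for each factor, and these points are fixed by $\mu_d$. Hence $\Delta_G$ is $(t-1)^{r_G-1}$ times the characteristic polynomial on $H^1(B)$. The latter has no root at $1$, because $B/\mu_d=\mathbb P^1$.

Lemmas 4.3 and 4.4 now give $\Delta_C=(t-1)^{r-r_G}\Delta_G$, which proves the theorem. Taking degrees,
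$$\deg\Delta_C=\Big(\frac dp-1\Big)\Big(\frac dq-1\Big)+r-r_G.$$
This differs from $d^2/(pq)$ by less than $2d$, which proves the corollary. ∎
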